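# Exact Fully Dynamic Minimum Weight Cycle in Near-Linear Worst-Case Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karczmarz (ICALP 2021) gave two algorithms that maintain the minimum weight of a cycle in a digraph under vertex updates. One is $(1+\varepsilon)$-approximate with amortized update time $\tilde O(m\log(W)/\varepsilon)$. The other is exact with worst-case update time $\tilde O(mn^{2/3})$. We maintain the *exact* value, for integer weights of absolute value at most $W$, in *worst-case* update time $\tilde O(m\log^2 W)$. The algorithm is Monte Carlo and works against an adaptive adversary. If negative cycles may appear, the same bound holds amortized. For arbitrary real weights we obtain a $(1+\varepsilon)$-approximation in update time $\tilde O(m\log^2(1/\varepsilon))$, and the exact value in worst-case update time $\tilde O(m\sqrt n)$.

## 1. Introduction

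Let $G$ be a weighted digraph on a fixed set $V$ of $n\ge2$ vertices, initially without edges. A *vertex update* changes arbitrarily the edges incident to one vertex, called its *centre*. After each update we want $\phi(G)$, the minimum weight of a cycle. We set $\phi(G)=\infty$ if $G$ is acyclic and $\phi(G)=-\infty$ if $G$ has a negative cycle.

Throughout, $m$ is the current number of edges and $\bar m=m+n\log n$. In $\tilde O$ bounds we write $m$ for $m+n$.

### Previous results

To our knowledge, the best known bounds for vertex updates are the following.

| Reference | Answer | Update time | Type |
|---|---|---|---|
| Demetrescu–Italiano [DI04], Thorup [T04] | exact | $\tilde O(n^2)$ | amortized, deterministic |
| Mao [M24] | exact, no negative cycles | $\tilde O(n^{2.5})$ | worst-case, Monte Carlo |
| Karczmarz [K21, Thm. 4] | exact | $O(\bar m\,n^{2/3}\log^{4/3}n)$ | worst-case, Monte Carlo |
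| Karczmarz [K21, Thm. 1] | $(1+\varepsilon)$-approximate | $O(\bar m\log(C/c)/\varepsilon)$ | amortized, deterministic |

The first two rows maintain all-pairs distances. The last row assumes that all positive cycle weights lie in $[c,C]$. For unweighted graphs, the method of [K21] gives exact answers in time $\tilde O(m\sqrt n)$.

### New results

Fix any positive integer constant $\kappa$. In all three theorems, for a fixed update sequence, each answer is correct with probability at least $1-n^{-\kappa}$. The time bounds hold with certainty.

**Theorem 1 (main).** Suppose the weights are integers in $[-W,W]$. Then $\phi(G)$, and a minimum weight cycle when $\phi(G)$ is finite, can be maintained exactly with update time
$$O(\bar m\,\log^3 n\,\log^2(nW)).$$
The bound is worst-case if $G$ never has a negative cycle, and amortized in general. Even against an adaptive adversary who sees the reported values and cycles, the first $t$ answers are all correct with probability at least $1-tn^{-\kappa}$.

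**Theorem 2.** For arbitrary real weights and $\varepsilon\in(0,1]$, a $(1+\varepsilon)$-approximation of $\phi(G)$ can be maintained against an oblivious adversary with update time
$$O(\bar m\,\log^3n\,\log^2(n/\varepsilon)).$$
The bound is worst-case if $G$ never has a negative cycle, and amortized in general.

**Theorem 3.** For arbitrary real weights, with negative cycles allowed, $\phi(G)$ can be maintained exactly with worst-case update time $O(\bar m\sqrt n\log^2n)$.

Theorem 1 uses a word RAM with words of $\Omega(\log(nW))$ bits. Theorems 2 and 3 also use unit-cost arithmetic on real weights.

For polynomially bounded integer weights, Theorem 1 gives exact answers in the time that [K21, Thm. 1] needs for an approximation, up to logarithmic factors. It removes the factor $n^{2/3}$ from the previous exact bound, and it is new even for unweighted graphs. Reporting cycles against an adaptive adversary was left open in [K21]. Theorem 2 improves the dependence on $\varepsilon$ exponentially and removes the dependence on $C/c$. Theorem 3 improves [K21, Thm. 4] under the same hypotheses.

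As a function of $m$, Theorem 1 is conditionally optimal up to subpolynomial factors. As observed in [K21], update time $O(m^{1-\delta})$ would give a static $O(m^{2-\delta})$ algorithm, contradicting the $k$-Cycle hypothesis [DV20].

Our algorithms are randomized. The approximation algorithm of [K21] is deterministic, and it has fewer logarithmic factors when $\varepsilon$ is constant and $C/c$ is polynomial. We leave open whether Theorem 1 can be derandomized or extended to real weights.

### Method and credit

The lightest cycle through a given *root* vertex is found by one run of Dijkstra's algorithm. We maintain polylogarithmically many roots, one of which lies on a minimum weight cycle with high probability.

The main step (Section 4) shrinks a set of roots so that it stays good for the next $d$ updates. It packs light cycles with low congestion, doubling the price of a vertex each time the vertex is used. Consider a future optimal cycle. If it is expensive, sampling vertices by price hits it. If it is cheap and its root was discarded, then we packed so many cycles of no greater weight that $d$ updates cannot destroy them all.

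This step needs a restricted shortest path routine that may exceed the price budget but is exact in length. The algorithm of [GRKL01] has this property but takes $\tilde O(mn)$ time. Ashvinkumar [A26] recently achieved time $\tilde O(m\log(nW)/\varepsilon^9)$ with a $(1+\varepsilon)$ error in both length and cost. Section 3 obtains exact length in near-linear time, with a logarithmic loss in cost. It uses two ideas from [A26]: a dynamic program over the ticks of a random clock, and path retrieval by conditional expectations. Our change is to use a clock only for cost, to charge length additively, and to make the error smaller than one unit of length.

Multiplicative prices are standard in packing algorithms [GK07]. Congestion arguments for dynamic shortest paths go back to [T05, ACK17]. Rebuilding in the background at geometrically growing intervals follows [OL81]; see also [M24].

## 2. Preliminaries

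Graphs may have loops but no parallel edges. Cycles are simple, and closed walks have at least one edge. For $X\subseteq V$, the graph $G-X$ is $G$ without the edges incident to $X$. Put
$$\lambda=\lceil\log_2n\rceil+1.$$

Suppose $G$ has no negative cycle. Then every closed walk through a vertex $s$ contains a cycle through $s$ of no greater weight. Let $\phi(G,X)\in[0,\infty]$ be the minimum weight of a cycle, or equivalently of a closed walk, that meets $X$.

The graph $G^s$ is obtained by splitting $s$ into $s^+$, which gets the outgoing edges, and $s^-$, which gets the incoming edges. Cycles through $s$ correspond to simple $s^+$–$s^-$ paths.

A potential $p$ is *feasible* if all reduced weights $w(uv)+p(u)-p(v)$ are nonnegative. Reduced weights preserve the weights of closed walks. So, given a feasible potential, a lightest cycle through $s$ can be found in $O(\bar m)$ time.

If $G$ has no negative cycle, let $p_G(u)$ be the minimum weight of a possibly empty path ending at $u$. This potential is feasible. For integer weights in $[-W,W]$, its reduced weights are integers in $[0,nW]$. The next lemma is standard; compare [K21, §3.1].

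**Lemma 4.** Given a feasible potential $p$ of $G-v$, in $O(\bar m)$ time we can either detect a negative cycle in $G$ or compute $p_G$.

*Proof.* Let $\Lambda=\max|p|+\max|w|$. Setting $p(v^+)=\Lambda$ and $p(v^-)=-\Lambda$ gives a feasible potential of $G^v$. With two runs of Dijkstra's algorithm in $G^v$, compute the distance $f(u)$ from $v^+$ to $u$, and the minimum weight $g(u)$ of a possibly empty path ending at $u$.

The graph $G$ has a negative cycle exactly when $f(v^-)<0$. Otherwise shortest paths can be taken simple, so $p_G(v)=g(v^-)$ and $p_G(u)=\min\{g(u),\,g(v^-)+f(u)\}$ for $u\ne v$. ∎

## 3. Restricted shortest paths with exact length

**Lemma 5.** Let $H$ be a digraph with $\nu$ vertices and $m$ edges, and let $a\neq b$ be vertices. Each edge has an integer length $\ell_e\in[0,U]$, where $U\ge1$ is an integer, and a cost $c_e\in[0,1]$. The costs have a common denominator $\nu^{O(1)}$. Let $\mathrm{OPT}$ be the minimum length of an $a$–$b$ path of cost at most $1$.

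A deterministic algorithm running in time $O((m+\nu\log\nu)\log(\nu U))$ returns either nothing or a simple $a$–$b$ path $P$ with $c(P)=O(\log(\nu U))$. If $\mathrm{OPT}<\infty$, it returns a path, and $\ell(P)\le \mathrm{OPT}$.

For intuition, consider a traveller with $q$ lives who loses a life with probability $c_e$ when crossing $e$. She pays for the length travelled, and pays a large penalty if she runs out of lives. On a path of cost at most $1$ this happens with probability at most $1/q!$. The proof itself uses no probability.

*Proof.* Let $q$ be the least positive integer with $q!\ge(q+2)\nu^2U$. Put
$$Q=(q+2)\nu,\qquad M=Q\nu U.$$
Then $M\le q!$, and both $q$ and $\log M$ are $O(\log(\nu U))$.

**The table.** Set $F_0(v)=M$ for every $v$, including $b$. For $j=1,\dots,q$, compute $F_j$ as follows. Put all vertices in a heap, with key $0$ for $b$ and key $F_{j-1}(v)$ for every other $v$. Repeatedly extract a vertex $u$ of minimum key, and let $F_j(u)$ be that key. For each edge $e=vu$, let
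$$\rho_j(e)=Q\ell_e+\big\lceil(1-c_e)F_j(u)+c_eF_{j-1}(u)\big\rceil .$$
If $v$ is still in the heap and its key exceeds $\rho_j(e)$, lower the key to $\rho_j(e)$ and record $e$ at $(v,j)$.

The table has three properties.

1. $0\le F_j(v)\le F_{j-1}(v)$ for all $v$, and $F_j(b)=0$.
2. $F_j(v)\le\rho_j(e)$ for every edge $e=vu$.
3. If $v\ne b$ and $F_j(v)<F_{j-1}(v)$, then the last edge $e=vu$ recorded at $(v,j)$ satisfies $F_j(v)=\rho_j(e)$, and $u$ was extracted before $v$ in round $j$.

Properties 1 and 3 are immediate. Property 1 gives $\rho_j(e)\ge F_j(u)$, so the extracted keys are nondecreasing. If $v$ is extracted after $u$, the key update gives property 2. Otherwise $F_j(v)\le F_j(u)\le\rho_j(e)$.

**Upper bound.** We claim that every $v$–$b$ path $P$ with $h$ edges satisfies, for $0\le j\le q$,
$$F_j(v)\le Q\ell(P)+h+M\,\frac{c(P)^j}{j!},\tag{1}$$
where $0^0=1$. This is clear if $j=0$ or $h=0$. Otherwise let $e$ be the first edge of $P$, and let $\gamma$ be the cost of the rest. Property 2 and induction on $h$ give
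$$F_j(v)\le Q\ell(P)+h+M\left((1-c_e)\frac{\gamma^j}{j!}+c_e\frac{\gamma^{j-1}}{(j-1)!}\right).$$
Since $(\gamma+c_e)^j\ge\gamma^j+jc_e\gamma^{j-1}$, this proves (1).

If $\mathrm{OPT}<\infty$, apply (1) to a simple optimal path and use $M\le q!$. This gives
$$F_q(a)\le Q\cdot \mathrm{OPT}+\nu\le Q(\nu-1)U+\nu.\tag{2}$$
We therefore return nothing if $F_q(a)>Q(\nu-1)U+\nu$. Otherwise we retrieve a path.

**Retrieval.** A state consists of an $a$–$v$ walk $P$, an index $j$, and a positive integer $z$. Its value is
$$\Phi=Q\ell(P)+F_j(v)+z.$$
Start with the empty walk at $a$, with $j=q$ and $z=1$. While $v\ne b$ and $j\geq1$, do the following.

- If $F_j(v)=F_{j-1}(v)$, decrease $j$ by one. This does not change $\Phi$.
- Otherwise append the edge $e=vu$ from property 3. Replace $(j,z)$ by whichever of
$$\big(j,\ \lceil(1+c_e/2)z\rceil\big)\qquad\text{and}\qquad\big(j-1,\ \lceil(1+c_e/2)z/2\rceil\big)$$
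gives the smaller value.

In the second case, the average of the two candidate values with weights $1-c_e$ and $c_e$ is at most
$$Q\ell(P)+\rho_j(e)+(1+c_e/2)(1-c_e/2)z+1\le\Phi+1,$$
where $P,j,z,\Phi$ refer to the old state. So each appended edge raises $\Phi$ by at most $1$.

By the extraction order in property 3, at most $\nu-1$ edges are appended from states with any given $j$. Hence the process stops after $O(q\nu)$ steps, and at all times
$$\Phi\le F_q(a)+q\nu\le Q(\nu-1)U+(q+1)\nu<M.\tag{3}$$
A state with $j=0$ has value greater than $M$. So the process stops at $v=b$.

If $\mathrm{OPT}<\infty$, then (2) and (3) give
$$Q\ell(P)\le Q\cdot \mathrm{OPT}+(q+1)\nu<Q(\mathrm{OPT}+1).$$
Lengths are integers, so $\ell(P)\le \mathrm{OPT}$.

The number $z$ is halved at most $q$ times, and $1+y\ge2^y$ for $y\in[0,1]$. Therefore
$$M>z\ge2^{-q}\prod_{e\in P}(1+c_e/2)\ge2^{-q+c(P)/2},$$
and so $c(P)\le2(q+\log_2M)$. Finally, removing closed subwalks makes $P$ simple and increases neither its length nor its cost.

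The running time is dominated by $q$ runs of Dijkstra's algorithm with Fibonacci heaps. All table entries and state values have $O(\log(\nu U))$ bits. ∎

## 4. Shrinking a set of roots

Given vertex prices $x_v>0$, the *price* $x(C)$ of a closed walk $C$ is the sum of the prices of its distinct vertices.

**Definition.** Let $N$ be a power of two with $1\le N\le2^{\lambda-1}$, and let $K,\alpha\ge1$. An *$(N,K,\alpha)$-oracle* takes a graph, a root $s$, and prices $x_v\in(0,2]$ that are multiples of $1/N$. It has two properties.

- **(O1)** It returns either nothing, or a closed walk $C$ through $s$ with $x(C)\le K$ and with $x_v\le1$ for all $v\in C$.
- **(O2)** If some cycle $C^*$ through $s$ has $x(C^*)\le1$, then it returns a walk $C$, and $w(C)\le\alpha\,w(C^*)$ for every such $C^*$.

Let $\mathcal T(m)\ge m+n$ be a nondecreasing bound on its running time. Section 6 constructs the oracles.

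**Lemma 6.** Fix an $(N,K,\alpha)$-oracle that can be run on the subgraphs of $G$. There are a number $B=O(K\lambda^2)$ and a randomized procedure $\mathrm{Shrink}(G,S,d)$ with the following properties. It takes $S\subseteq V$ and an integer $d$ with $n/(N\lambda)\le d\le 4n$, and returns a set $S'\subseteq V$.

**(a)** Always $|S'|\le|S|/4+Bd$.

**(b)** Fix a set $D$ with $|D|\le d$, and a graph $G'$ without negative cycles such that $G'-D=G-D$. With probability at least $1-n^{-\kappa-1}$,
$$\phi(G',S'\cup D)\le\alpha\,\phi(G',S\cup D).$$

**(c)** Let $m^*=\min_{|D|\le d}|E(G-D)|$. After an initial phase taking $O(|E(G)|+n)$ time, the procedure consists of $O(|S|+Bd)$ steps, each taking $O(\mathcal T(m^*))$ time.

*Proof.* Let $T=d\lambda+1$. The procedure has four phases. Phase 1 serves only to express the running time in terms of the current number of edges.

1. Copy $G$. Up to $2d\lambda$ times, while edges remain, choose a vertex with the most incident edges and delete those edges. Let $R$ be the set of chosen vertices.
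2. Set $x_v=1/N$ for all $v$. Partition $S$ into groups $S_1,\dots,S_{4T}$, possibly empty, each of size at most $\lceil|S|/(4T)\rceil$. For $g=1,\dots,4T$ in turn:
   - Call the oracle on $G-R$, with the current prices, for every root $s\in S_g$.
   - If no walk is returned, put $\mu_g=\infty$.
   - Otherwise let $C_g$ be a lightest returned walk, put $\mu_g=w(C_g)$, and double the price of each vertex of $C_g$.
3. *Keep* the $T$ groups with the smallest values $\mu_g$, breaking ties by index.
4. Let $Y$ be the least power of two that is at least $9Kd\lambda$. Make $(\kappa+1)\lambda Y$ independent draws. Each draw yields vertex $v$ with probability $x_v/Y$, using the final prices, and yields nothing with the remaining probability.

The output $S'$ consists of $R$, the kept groups, and the drawn vertices.

By (O1), doubling the prices on one walk raises the total price by at most $K$. The final total is thus at most $n/N+4TK\le9Kd\lambda$, so phase 4 is well defined.

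Suppose a vertex lies on $k$ of the walks $C_g$. When the last of them was found, its price was $2^{k-1}/N$, and by (O1) this is at most $1$. Hence
$$\text{every vertex lies on at most }\lambda\text{ of the walks }C_g.\tag{4}$$

*Proof of (a).* The kept groups contain at most $|S|/4+T$ vertices. Therefore
$$|S'|\le|S|/4+T+2d\lambda+(\kappa+1)\lambda Y=|S|/4+O(K\lambda^2d).$$

*Proof of (b).* We may assume that $\phi(G',S\cup D)$ is finite. Fix a cycle $C^*$ of $G'$ attaining it. If $C^*$ meets $D$, $R$, or a kept group, we are done. Otherwise $C^*$ is a cycle of $G-R$ with the same weight, and it passes through a vertex of some group $S_g$ that was not kept. Phases 1–3 are deterministic, so we may distinguish two cases by the final prices.

*Case 1: $x(C^*)>1$.* Each draw hits $C^*$ with probability more than $1/Y$. All draws miss it with probability at most $e^{-(\kappa+1)\lambda}\le n^{-\kappa-1}$.

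*Case 2: $x(C^*)\le1$.* Prices only increase, so $C^*$ had price at most $1$ when $S_g$ was processed. By (O2), $\mu_g\le\alpha w(C^*)$. Each of the $T$ kept groups $S_h$ therefore has a walk $C_h$ with
$$w(C_h)=\mu_h\le\mu_g\le\alpha w(C^*).$$
By (4), the set $D$ meets at most $d\lambda<T$ of these walks. So one of them is a closed walk of $G-D=G'-D$. It passes through its root, which belongs to $S'$. Hence $\phi(G',S')\le\alpha w(C^*)$.

*Proof of (c).* Phase 1 takes linear time if vertices are kept in buckets by degree. We show that $|E(G-R)|\le m^*$.

Let $D^*$ attain $m^*$. If $m^*+y$ edges remain, with $y>0$, then at least $y$ of them are incident to $D^*$. So the next chosen vertex deletes at least $y/d$ edges. After $2d\lambda$ choices, the excess over $m^*$ is at most $n^2e^{-2\lambda}<1$, which proves the claim.

The remaining work consists of $|S|$ oracle calls with $O(n)$ bookkeeping each, an $O(T)$-time selection, and $O(Bd)$ draws. Each draw takes $O(n)$ time. ∎

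## 5. The dynamic algorithm

Let $G_t$ be the graph after update $t$, and let $m_t$ be its number of edges. For integers $a\le b$, let $D(a,b)$ be the set of centres of the updates $t\ge1$ with $a<t\le b$. For $0\le a\le b$ we have $G_a-D(a,b)=G_b-D(a,b)$.

**Proposition 7.** Suppose an $(N,K,\alpha)$-oracle can be run on all subgraphs of all the graphs $G_t$. In worst-case time $O(K\lambda^3\,\mathcal T(m_t))$ for update $t$, we can maintain a set $A(t)$ of size $O(K\lambda^2+K\lambda n/N)$ with the following property. For a fixed update sequence and each $t$ such that $G_t$ has no negative cycle, with probability at least $1-n^{-\kappa}$,
$$\phi(G_t,A(t))\le\alpha^{\lambda}\phi(G_t).$$

*Proof.* Let $r=\lambda-1$, so that $n\le 2^r<2n$. Let $i_0$ be the least integer $i\ge0$ with $2^i\ge n/(N\lambda)$. Then $i_0\le r$. We define sets $A_i(t)$ for $i_0\le i\le r$, and put $A(t)=A_{i_0}(t)$.

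At the top level, $A_r(t)=V$. For $i_0\le i<r$ and each positive multiple $\tau$ of $2^i$, we run the job
$$S_{i,\tau}=\mathrm{Shrink}\big(G_\tau,\ A_{i+1}(\tau),\ 2^{i+2}\big)$$
with fresh random bits. During update $\tau$, the job copies its input, including any potential that the oracle needs, and performs its initial phase. Its remaining steps are spread evenly over updates $\tau,\dots,\tau+2^i-1$. For $\tau\le0$, put $S_{i,\tau}=\emptyset$.

Let $\sigma_i(t)=2^i(\lfloor t/2^i\rfloor-1)$, and define
$$A_i(t)=S_{i,\sigma_i(t)}\cup D(\sigma_i(t),t).$$
Since $2^i\le t-\sigma_i(t)<2^{i+1}$, the required job finishes before update $t$. The set $A_i(t)$ can then be formed in $O(n)$ time.

**Size.** We show by downward induction that $|A_i(t)|\le(8B+4)2^i$. This holds for $i=r$. For $i<r$, Lemma 6(a) gives
$$|A_i(t)|\le\tfrac14(8B+4)2^{i+1}+B2^{i+2}+2^{i+1}=(8B+4)2^i.$$
The stated bound on $|A(t)|$ follows because $2^{i_0}\le\max\{1,\,2n/(N\lambda)\}$.

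**Time.** By Lemma 6(c), a job at level $i$ has $O(B2^i)$ steps, so it performs $O(B)$ steps per update. Suppose it started at time $\tau$ and is running at time $t$. Then $|D(\tau,t)|<2^i$, so its parameter $m^*$ satisfies
$$m^*\le|E(G_\tau-D(\tau,t))|\le m_t.$$
At most one job per level is running. The total time for update $t$, including initial phases, is therefore $O(\lambda B\,\mathcal T(m_t))$.

**Correctness.** Fix $t$. Put $t_{i_0}=t$ and $t_{i+1}=\sigma_i(t_i)$. Let $k$ be the first index such that $k=r$ or $t_{k+1}\le0$. For $i_0\le i\le k$, put
$$X_i=A_i(t_i)\cup D(t_i,t).$$
Then $X_{i_0}=A(t)$. The set $X_k$ either equals $V$ or contains the centres of all updates so far. In both cases it meets every cycle of $G_t$, so $\phi(G_t,X_k)=\phi(G_t)$.

Now let $i_0\le i<k$, and write $\tau=t_{i+1}$ and $D=D(\tau,t)$. Then
$$X_i=S_{i,\tau}\cup D,\qquad X_{i+1}=A_{i+1}(\tau)\cup D,\qquad |D|\le t-\tau<\sum_{j=0}^{i}2^{j+1}<2^{i+2}.$$
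The input $A_{i+1}(\tau)$ of this job depends only on the updates and on the random bits of higher levels. Condition on those bits and apply Lemma 6(b) with $G'=G_t$. With probability at least $1-n^{-\kappa-1}$,
$$\phi(G_t,X_i)\le\alpha\,\phi(G_t,X_{i+1}).$$
There are at most $r\le n$ such inequalities. A union bound finishes the proof. ∎

Given a feasible potential of $G_t$, we compute the answer $\phi(G_t,A(t))$ by one run of Dijkstra's algorithm per root. It is never smaller than $\phi(G_t)$. The total update time is
$$O\big(K\lambda^3\,\mathcal T(m)+(K\lambda^2+K\lambda n/N)\,\bar m\big).\tag{5}$$

## 6. Proofs of the theorems

In Sections 6.1–6.3 we assume that $G$ never has a negative cycle, and we maintain $p_G$ by Lemma 4. Section 6.4 removes this assumption.

### 6.1 Integer weights: the exact value

Take $N=2^{\lambda-1}$. Given a root $s$ and prices $x$, the oracle first deletes all edges incident to vertices of price greater than $1$. It gives each remaining edge its reduced weight as length and the price of its head as cost. It then splits $s$ and applies Lemma 5 with $a=s^+$, $b=s^-$, $\nu=n+1$ and $U=nW$.

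A simple $a$–$b$ path corresponds to a cycle through $s$. The length of the path is the weight of the cycle, and the cost of the path is its price. So this is an $(N,K,1)$-oracle with
$$K=O(\log(nW)),\qquad\mathcal T(m)=O(\bar m\log(nW)).$$
Substituting in (5) gives exact answers in worst-case update time $O(\bar m\log^3n\log^2(nW))$.

### 6.2 Reporting a cycle against an adaptive adversary

We arrange that the correct output depends only on the update sequence. Identify $V$ with $\{0,\dots,n-1\}$, and give each closed walk the score
$$\hat w(C)=n\,w(C)+\min V(C).$$
If $\phi(G)$ is finite, the minimum score is $n\phi(G)+u^*$, where $u^*$ is the least vertex on any minimum weight cycle.

For a root $s$, build a graph from two copies of $G^s$. Each copied edge has length $n$ times its reduced weight, and cost half the price of its head. For each vertex $u$, add an edge of length $u$ and cost $0$ from its first copy to its second copy. Here both $s^+$ and $s^-$ have number $s$. Let $a$ be the first copy of $s^+$ and $b$ the second copy of $s^-$. This graph has two properties.

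- Every $a$–$b$ path $P$ projects to a closed walk through $s$ with score at most $\ell(P)$ and price at most $2c(P)$.
- Every closed walk $C$ through $s$ yields an $a$–$b$ path with length at most $\hat w(C)$ and cost at most $x(C)$.

For the second property, cut $C$ at its visits to $s$ and keep a piece containing $\min V(C)$. Lift this piece, switching copies at that vertex, and remove closed subwalks. The resulting simple path pays half the price of each vertex of $C$ at most twice.

Thus Dijkstra's algorithm on this graph finds the minimum score of a closed walk through $s$. After deleting vertices of price greater than $1$, Lemma 5 gives an oracle for scores with the asymptotic bounds of Section 6.1. It satisfies (O2) with $\alpha=1$ for all closed walks $C^*$.

The proofs of Lemma 6 and Proposition 7 now apply with $\hat w$ in place of $w$, taking $C^*$ to be a minimizing closed walk. Indeed, minima are attained because scores are nonnegative integers, and a walk avoiding $D$ has the same score in $G$ and $G'$. We therefore obtain $\phi(G)$ and $u^*$ with probability at least $1-n^{-\kappa}$. We report the lightest cycle through $u^*$ found by a fixed deterministic procedure.

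Now consider an adaptive adversary, and fix its random bits. Let $\pi$ be the update sequence it produces when it always receives these canonical outputs. The sequence $\pi$ does not depend on our random bits. The real interaction follows $\pi$ up to our first noncanonical output. So the probability of such an output within $t$ updates is at most $tn^{-\kappa}$.

### 6.3 Real weights: approximation

Let $\delta=\varepsilon/(2\lambda)$. Form the path instance of Section 6.1, which now has nonnegative real lengths. We round the lengths using the bottleneck estimate of [LR01].

Let $\theta$ be the least edge length such that the edges of length at most $\theta$ contain an $a$–$b$ path of cost at most $1$. Sorting and binary search find $\theta$ with $O(\log n)$ runs of Dijkstra's algorithm on the costs. If there is no such $\theta$, return nothing. If $\theta=0$, return the path found.

Otherwise $\theta\le \mathrm{OPT}\le n\theta$. Delete the edges longer than $n\theta$, and apply Lemma 5 with the integer lengths
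$$\ell'_e=\lceil n\ell_e/(\delta\theta)\rceil\le\lceil n^2/\delta\rceil.$$
Each $\ell'_e$ can be found by binary search in $O(\log(n/\delta))$ time. If $P^*$ is a simple optimal path, the returned path $P$ satisfies
$$\ell(P)\le\frac{\delta\theta}{n}\ell'(P)\le\frac{\delta\theta}{n}\ell'(P^*)\le \mathrm{OPT}+\delta\theta\le(1+\delta)\mathrm{OPT}.$$

This is an $(N,K,1+\delta)$-oracle with $K=O(\log(n/\varepsilon))$ and $\mathcal T(m)=O(\bar m\log(n/\varepsilon))$. Since $(1+\delta)^\lambda\le e^{\varepsilon/2}\le1+\varepsilon$, Proposition 7 and (5) give the worst-case part of Theorem 2.

### 6.4 Allowing negative cycles

We use the queue technique of [K21, §3]. Keep a queue $Z$ of suspended vertices, and run the algorithm above on $G-Z$. This graph will never have a negative cycle.

On an update centred at $v$, put $v$ at the back of $Z$, moving it there if it is already in $Z$. Then, while $Z\ne\emptyset$, use Lemma 4 to test whether restoring the front vertex creates a negative cycle.

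- If it does, stop and report $-\infty$. This answer is correct.
- If it does not, remove that vertex from $Z$.

If $Z$ becomes empty, report the answer for $G-Z=G$.

Each suspension or restoration is one vertex update to $G-Z$. Charge the suspension, and the failed test if there is one, to the current update. Both concern subgraphs of the current graph.

Charge a successful test and restoration of $u$ to the last update $t'$ centred at $u$. The queue is ordered by time of last update, and no vertex outside $Z$ has been updated more recently than a vertex in $Z$. So just after $u$ is restored, $G-Z$ is a subgraph of $G_{t'}$.

Each update $t$ is thus charged for $O(1)$ operations on graphs with at most $m_t$ edges. This gives the amortized bounds. The reduction is deterministic, so the probability guarantees are unchanged. This completes the proofs of Theorems 1 and 2. ∎

### 6.5 Real weights: the exact value

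We use the following result of [K21, §6.3]. Under vertex updates to an initially empty real-weighted digraph, one can maintain whether it has a negative cycle, and a feasible potential whenever it has none, in deterministic worst-case update time $O(\bar m)$.

Let $N\ge1$ be a power of two with $N=\Theta(\sqrt n/\log n)$. The oracle is the classical dynamic program over costs [J66]. Put $f(s,0)=0$, and $f(v,k)=\infty$ for all other pairs with $k\le0$. For $k=1,\dots,N$, put
$$f(v,k)=\min_{uv\in E}\big(f(u,k-Nx_v)+w(uv)\big).$$
Each $Nx_v$ is a positive integer, so the recurrence is well defined even when the graph has negative cycles. The value $f(v,k)$ is the minimum weight of an $s$–$v$ walk whose edge heads have total price $k/N$, counted with multiplicity.

Return a walk attaining $\min_{1\le k\le N}f(s,k)$ if this minimum is finite, and nothing otherwise. This is an $(N,1,1)$-oracle on all graphs, with $\mathcal T(m)=O(N(m+n))$.

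Run the algorithm of Proposition 7 at all times. If $G_t$ has a negative cycle, report $-\infty$. Otherwise use the maintained potential to report $\phi(G_t,A(t))$. Lemma 6(b) places no condition on negative cycles in the earlier graph $G$, so the answer is correct with probability at least $1-n^{-\kappa}$. By (5), the worst-case update time is
$$O\big(\lambda^3N(m+n)+(\lambda^2+\lambda n/N)\bar m\big)=O(\bar m\sqrt n\log^2n).$$
This proves Theorem 3. ∎
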